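# Lipschitz bounds and the limits of the Uhlenbeck structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much nonuniform ellipticity the radial structure can sustain in vector-valued variational problems. Minimizers of $\int\Phi(|Du|)-f\cdot u$, with $f\in L(n,1)$, are locally Lipschitz when the ellipticity ratio grows at most like $\Phi^\sigma$ with $\sigma<2/(n-2)$. Counterexamples exist for every $\sigma>2/(n-2)$. In particular, the Uhlenbeck structure does not by itself imply Lipschitz regularity, even for analytic, uniformly convex integrands. We also find the critical growth rates when no bound is imposed on the ellipticity ratio. In the plane no upper bound of any kind is needed.

## 1. Introduction

This paper concerns the functionals

$$\mathcal F(w;\Omega):=\int_\Omega\big[\Phi(|Dw|)-f\cdot w\big]\,dx,\qquad w:\Omega\subset\mathbb R^n\to\mathbb R^N,\quad n\ge2. \tag{1.1}$$

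The datum $f$ belongs to

$$\mathfrak X:=L(n,1)\ \text{ if } n>2,\qquad \mathfrak X:=L^2(\log L)^{\mathfrak a},\ \mathfrak a>2,\ \text{ if } n=2. \tag{1.2}$$

The function $\Phi:[0,\infty)\to[0,\infty)$ is convex, $\Phi(0)=0$, and its right derivative satisfies

$$t\mapsto \Phi'(t)/t^{p-1}\ \text{ is positive and nondecreasing on }[1,\infty),\text{ for some } p>1. \tag{1.3}$$

This is the large-gradient form of the monotonicity assumption in De Filippis & Mingione [7].

**Definition.** A map $u\in W^{1,1}_{\rm loc}(\Omega;\mathbb R^N)$ is a *minimizer* if $\Phi(|Du|)\in L^1_{\rm loc}$ and $\mathcal F(u;\Omega')\le\mathcal F(u+\varphi;\Omega')$ for all open $\Omega'\Subset\Omega$ and all $\varphi\in W^{1,1}_0(\Omega';\mathbb R^N)$.

In [7] the authors seek the weakest conditions on data and coefficients that preserve Lipschitz regularity, assuming that it holds for the homogeneous autonomous problem. We examine that assumption.

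**Problem.** *For which $\Phi$ are the minimizers of (1.1) locally Lipschitz?*

General convex vectorial integrals have singular minimizers [15, 19]. Dependence on $|Dw|$ alone is the standard remedy, going back to Uhlenbeck [21] and, for equations, to Ural'tseva [22]. Under (1.3), the ellipticity ratio of (1.1) at large gradients is comparable to

$$\mathcal R(t):=t\Phi''(t)/\Phi'(t).$$

For bounded $\mathcal R$ we refer to [9, 16, 20]. Marcellini [13] and Marcellini & Papi [14] reached exponential growth, bounding $\Phi''$ by powers, arbitrarily close to one, of lower order quantities; see also [8]. Beck & Mingione [2] allow $f\in\mathfrak X$ and require

$$\mathcal R(t)\lesssim\Phi(t)^\sigma \tag{1.4}$$

with $\sigma<2/n$, and with a further restriction when $f\not\equiv0$. Condition (1.4), with a smaller exponent, is also the main hypothesis of the nonautonomous theory in [7]. For scalar problems of $(p,q)$-growth, Bella & Schäffner [3] and Schäffner [17] improved $2/n$ to $2/(n-1)$.

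To our knowledge, it was not known whether any condition like (1.4) is needed for radial integrands. The superlinear scalar counterexamples in [12] are anisotropic, and the radial ones of De Filippis [6] have linear growth.

### 1.1. The radial structure is not enough

**Theorem 1.** *Let $n\ge3$, $N\ge2$ and $f\equiv0$. There are integers $1=P_1<P_2<\dots$ such that, for*

$$\Phi(t)=\sum_{j\ge1}(t/j)^{2P_j},$$

*the functional (1.1) has a bounded, Hölder continuous minimizer whose gradient is unbounded near every point of a set of positive Lebesgue measure.*

This integrand is real analytic and uniformly convex. Both everywhere and almost everywhere regularity fail for it.

### 1.2. The sharp rate of nonuniform ellipticity

The scale invariant quantity $[f]_B$ below is defined in (2.1). It is finite when $f\in\mathfrak X$.

**Theorem 2.** *Let $u$ be a minimizer of (1.1) under (1.2)–(1.3). Assume one of the following, where the inequalities hold for (almost) all $t\ge1$.*

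* **(a)** $n=2$.
* **(b)** $n>2$, $\Phi'\in{\rm Lip}_{\rm loc}[1,\infty)$, *and* $\mathcal R(t)\le\Lambda(1+\Phi(t))^\sigma$ *with* $0<\sigma<\frac2{n-2}$.
* **(c)** $n>2$, *and* $\log\Phi(\kappa t)\le\Lambda(1+\Phi(t))^\sigma$ *with* $\kappa>1$ *and* $0<\sigma<\frac2{n-2}$.
* **(d)** $f\equiv0$, $u\in L^\infty_{\rm loc}$, *and* $\log\Phi(t)\le\Lambda t^q$ *with* $0<q<2$.

*Then $Du\in L^\infty_{\rm loc}(\Omega)$. For every ball $B$ of radius $R$ with $2B\Subset\Omega$,*

$$\|Du\|_{L^\infty(B/2)}\le c\Big(1+\frac1{|B|}\int_B\Phi(|Du|)\,dx+[f]_B\Big)^{\theta}, \tag{1.5}$$

*where $c,\theta$ depend only on $n$, $\Phi$ and the parameters in the hypotheses. In case (d), the term $\|u\|_{L^\infty(2B)}/R$ is added inside the bracket.*

Cases (a), (c) and (d) require neither second derivatives of $\Phi$ nor any bound on $\mathcal R$. Case (c) covers all polynomial growth, with no gap condition, and all iterated exponentials. The exponents are optimal.

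**Theorem 3.** *Let $n\ge3$, $N\ge2$, $f\equiv0$, $p>1$, $\sigma>\frac2{n-2}$ and $q>\frac{2p}{n-2}$. There is $\Phi\in C^1[0,\infty)\cap C^\infty(0,\infty)$ with*

$$p-1\le\mathcal R(t)\le c(1+\Phi(t))^\sigma\quad(t>0),\qquad t^p/p\le\Phi(t)\le e^{ct^q}\quad(t\ge1),$$

*and a minimizer $u$ whose gradient is unbounded near every point of a set $\Sigma$ of positive measure. Moreover:*

* *if $q\ge2$, then $u$ is bounded;*
* *if $q=2$, then $u$ is essentially discontinuous at every point of $\Sigma$;*
* *if $q<2$, then $u$ is unbounded near every point of $\Sigma$.*

For $q\le p\sigma$ this integrand satisfies the inequalities in both (b) and (c). So $2/(n-2)$ cannot be increased in either condition.

### 1.3. Critical exponential growth

Condition (1.3) gives $t^p\le c(1+\Phi(t))$. Theorems 2 and 3 therefore yield the following.

**Corollary 4.** *Let $n\ge3$, $N\ge2$ and $f\equiv0$. Consider the class of integrands satisfying (1.3) and $\log\Phi(t)\lesssim t^q$ for large $t$.*

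1. *Minimizers are always locally Lipschitz if $q<\frac{2p}{n-2}$. This is false if $q>\frac{2p}{n-2}$.*
2. *Bounded minimizers are always locally Lipschitz if $q<\max\{2,\frac{2p}{n-2}\}$. This is false for larger $q$. When $p<n-2$, it is false at $q=2$ as well.*

We do not settle the borderline cases $\sigma=2/(n-2)$ and $q=2p/(n-2)$, and we do not treat coefficients depending on $x$.

### 1.4. Techniques and plan of the paper

The counterexamples use winding maps of the disc. Such a map is small, has gradient of constant length, and is calibrated by a weight decaying like $e^{-k^2}$, where $k$ is the winding number. Spreading it in the other $n-2$ directions occupies a volume of order $k^{2-n}$. The comparison of $k^2$ with $k^{n-2}$ produces the exponent $2/(n-2)$. Forcing singularities through boundary data and a divergence-free field goes back to Zhikov [23]; see also [10].

For regularity we show that the stress always decays at least at this rate. We combine outer variations, inner variations and the Bochner identity used in [21]. The cut-off function is then chosen by minimizing an auxiliary functional over probability measures. In case (b) we also show that the stress concentrates where $Du$ is almost of rank one.

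Several ingredients are borrowed. Optimization over radial cut-offs appears in [3], and interpolation against $\|u\|_{L^\infty}$ in [5]. Our comparison map is a variant of Lipschitz truncation [1]. The splitting of measures in Section 4.4 resembles the balayage in [4]. Serre's inequality [18] replaces Sobolev embedding at one point.

Sections 2 and 3 contain tools and the approximation of $\Phi$. Section 4 contains the a priori estimates. Theorem 2 is proved in Section 5, and Theorems 1 and 3 in Section 6.

## 2. Notation and tools

Matrices carry the Frobenius product and norm, and their divergence is taken by rows. We write $\operatorname{av}_E$ for the integral average over $E$. Let $f^*$ be the decreasing rearrangement of $|f|\mathbf 1_B$, and set

$$F(\tau):=\Big(\frac1\tau\int_0^\tau (f^*)^2\Big)^{1/2},\qquad [f]_B:=\int_0^{|B|}\tau^{1/n}F(\tau)\,\frac{d\tau}\tau . \tag{2.1}$$

This quantity dominates $\|f\|_{L^n(B)}$ up to a constant. It is invariant under $f\mapsto Rf(R\,\cdot)$ and does not increase when $f\mathbf 1_B$ is mollified. It is finite for $f\in\mathfrak X$: for $n>2$ this is Hardy's inequality, and for $n=2$ it follows from $\int_0^\tau(f^*)^2\lesssim|\log\tau|^{-\mathfrak a}$ for small $\tau$.

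**Lemma 2.1** (Serre [18, Theorem 2.3]). *If $T$ is a compactly supported Lipschitz field of symmetric positive semidefinite $n\times n$ matrices, then*

$$\|(\det T)^{1/n}\|_{L^{n/(n-1)}}\le c(n)\|\operatorname{div}T\|_{L^1}.$$

**Lemma 2.2** ([11, Lemma 6.1]). *Let $I\ge0$ be bounded on $[\frac14,\frac12]$, and suppose $I(a)\le\frac12I(a')+C(a'-a)^{-\ell}$ whenever $a<a'$. Then $I(\frac14)\le c(\ell)C$.*

We call $\Phi$ *regular* if $\Phi'\in C^\infty[0,\infty)$, $\Phi''>0$, and $\Phi'(t)/t$ is constant near $0$ and near $\infty$. For regular $\Phi$ and smooth $f$, the $W^{1,2}$-solutions of

$$-\operatorname{div}\big(\Phi'(|Du|)Du/|Du|\big)=f \tag{2.2}$$

are smooth in the interior, by the classical $C^{1,\alpha}$ theory [20, 21] and Schauder estimates.

## 3. Approximation of integrands

In proving Theorem 2 we may decrease $p$, so we assume $p\le2$ until the end of Section 5. Fix $\varepsilon\in(0,\frac18]$. In case (c) we also require $1+\varepsilon\le\kappa(1-4\varepsilon)$.

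**Lemma 3.1.** *There are regular integrands $\Phi_j\to\Phi$, converging locally uniformly, with the following properties. The constants are independent of $j$.*

1. *On $[2,\infty)$ we have $\mathcal R_j\ge p-1$ and $\Phi_j'(t)\ge t^{p-1}/c$.*
2. *In case (b), on $[2,\infty)$ we have $\mathcal R_j\le c(1+\Phi_j)^\sigma$ and $t\Phi_j'\le c(1+\Phi_j)^{1+\sigma}$.*
3. *For $M\ge4$ set $L_j(M):=1+\log\big(\Phi_j'(M)/\Phi_j'(M/2)\big)$. Then $L_j(M)\le c\big(1+\Phi_j((1-4\varepsilon)M)\big)^\sigma$ in case (c), and $L_j(M)\le cM^q$ in case (d).*

*Proof.* For $j\ge4$ let $\psi_j=\Phi'$ on $[1/j,j]$. Extend it by $jt\,\Phi'(1/j)$ on $[0,1/j]$ and by $t\,\Phi'(j)/j$ on $[j,\infty)$. Define $\Phi_j(0)=0$ and

$$\Phi_j'(t):=\int\psi_j(te^{-\tau})\varphi_j(\tau)\,d\tau+\tau_jt .$$

Here $\varphi_j$ is a smooth probability density supported in $(0,\tau_j)$, and $\tau_j\le1/j$ is so small that $|\Phi_j-\Phi|\le c/j$ on $[0,j]$.

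Since $p\le2$, the function $\psi_j/t^{p-1}$ is nondecreasing on $[1,\infty)$. This gives 1.

In case (b) we have $t\psi_j'\le c(1+\Phi(\min\{t,j\}))^\sigma\psi_j$ on $[1,\infty)$, which gives the first bound in 2. Integrating $(t\Phi_j')'=(1+\mathcal R_j)\Phi_j'$ gives the second.

For 3, let $T=\min\{M,j\}$. Then $\Phi_j'(M)\le(\Phi'(T)+1)M/T$ and $\Phi_j'(M/2)\ge\Phi'(1)M/(4T)$. By convexity,

$$L_j(M)\le c+\log(1+\Phi'(T))\le c+\log\big(1+\Phi((1+\varepsilon)T)\big).$$

Now apply (c) or (d). ∎

## 4. A priori estimates

In this section $\Phi$ is regular, $u\in C^\infty(\overline{B_1};\mathbb R^N)$ solves (2.2), and

$$|Du|\le1,\quad\|f\|_{L^n(B_1)}\le1,\quad \mathcal R\ge p-1\text{ on }[\tfrac12,1],\quad\Phi'(t_*)=1\text{ for some }t_*\in[\tfrac12,1). \tag{4.1}$$

Constants depend on $n,p$, and on $\varepsilon,\sigma$ when these occur. They never depend on $\Phi$.

### 4.1. Three identities

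Write $t=|Du|$ and $s=\Phi'(t)$. On $\{t>0\}$ set

$$P=\frac{Du}t,\quad Q=P^TP,\quad h=P\,D\log s,\quad X=P^Th,\quad Y=(I-Q)D\log t .$$

These are set to zero on $\{t=0\}$, where $D^2u=0$ almost everywhere. The eigenvalues $q_1\ge\dots\ge q_n\ge0$ of $Q$ sum to one. Equation (2.2) reads $\operatorname{div}P=-h-f/s$, and the symmetry of $D^2u$ gives $Y_i=P^\alpha_jD_jP^\alpha_i$. Hence

$$|X|\le|h|\le\sqrt n\,|DP|+|f|/s,\qquad|Y|+|\operatorname{div}Q|\le c|DP|. \tag{4.2}$$

For compactly supported Lipschitz test fields, the outer and inner variations are

$$\int sP:D\varphi=\int f\cdot\varphi, \tag{4.3}$$

$$\int tsQ:D\xi=\int\Phi(t)\operatorname{div}\xi+\int f\cdot Du\,\xi . \tag{4.4}$$

Since $D_ku^\alpha D_k(sP^\alpha_i)=ts(X+Y)_i$, differentiating (2.2) gives the Bochner identity

$$\operatorname{div}\big(ts(X+Y)\big)=\mathcal H-Df:Du,\qquad\mathcal H:=Ds\cdot Dt+ts|DP|^2 .$$

On $\{s\ge1\}$ we have $t\ge\frac12$. There $\mathcal H\ge(p-1)s|D^2u|^2$, because $|D^2u|^2=|Dt|^2+t^2|DP|^2$.

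Test the Bochner identity with a compactly supported Lipschitz $\Psi\ge0$ that vanishes on $\{s\le1\}$. Integrate the term containing $Df$ by parts, and absorb $\Psi|f||\Delta u|$ by Young's inequality. This gives

$$\frac12\int\Psi\mathcal H+\int ts(X+Y)\cdot D\Psi\le c\int\Psi\frac{|f|^2}s+\int|f||PD\Psi| . \tag{4.5}$$

For $1\le m\le n$ define

$$\hat s=\max\{s,2\},\qquad H=\{s>2\},\qquad g=g(s)=\min\{(s-1)_+,1\}\,\hat s^{m-1},$$

$$W=W_m=\int_0^tg(\Phi')\Phi'\,d\tau,\qquad\nu=\int_0^tg(\Phi')\Phi'\sqrt{\mathcal R}\,d\tau .$$

By monotonicity and $\mathcal R\ge p-1$ we have $W\le g\,ts$ and $W/c\le\nu\le c\hat s^m$. Also, for every $a\ge0$,

$$\hat s^{m-1}a+\hat s^{m-2}a^2\le2(\hat s^m+a^n). \tag{4.6}$$

Take $\Psi=g\,\Xi$ in (4.5), with $\Xi\ge0$ Lipschitz and compactly supported. Since $Y\cdot Ds\ge0$, we have

$$ts(X+Y)\cdot Dg\ge ts^2g'|h|^2,\qquad |f||PDg|=sg'|f||h| .$$

On $\{1<s<2\}$ the second expression is at most $ts^2g'|h|^2+c|f|^2$. On $H$, by (4.2), it is at most $\frac14g\mathcal H+cs^{m-2}|f|^2$. Therefore

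$$\frac14\int\Xi g\mathcal H+(m-1)\int_H\Xi\,ts^m|h|^2+\int g\,ts(X+Y)\cdot D\Xi\le c\int\Xi\hat s^{m-2}|f|^2+\int g|f||D\Xi| . \tag{4.7}$$

### 4.2. A gain of integrability

Set $T:=(s^m-2^m)_+Q+\nu I$.

**Lemma 4.1.** *Let $0\le\eta\le1$ be compactly supported in $B_1$ and vanish outside a set $\mathcal O\subset B_1$. Suppose $|D\eta|\le1/d$ with $d\le1$. Then*

$$d^2\int\eta^2g\mathcal H+d\,\big\|\eta(\det T)^{1/n}\big\|_{L^{n/(n-1)}}\le c\Big(1+\int_{\mathcal O}\hat s^m\Big).$$

*Proof.* The first term is bounded by (4.7) with $\Xi=\eta^2$, using (4.2), (4.6) and Young's inequality. Next, $|D\nu|=g\sqrt{ts\,Ds\cdot Dt}$ and $QDs^m=ms^mX$. Thus

$$|\operatorname{div}(\eta T)|\le c\,\eta g\sqrt{s\mathcal H}+c\,\eta g|f|+c\,\hat s^m|D\eta| .$$

Integrate, use the first bound and the Cauchy–Schwarz inequality, and apply Lemma 2.1. ∎

Since $q_1\ge1/n$, on $\{s\ge4\}$ we have

$$c\det T\ge s^m\nu^{n-1},\qquad c\det T\ge s^{2m}q_2\,\nu^{n-2}. \tag{4.8}$$

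If $m':=mn/(n-1)\le n$, then $W_{m'}\le\hat s^{m/(n-1)}W_m\le c+c(\det T)^{1/(n-1)}$. Consequently

$$\int_{B_{\varrho/2}}W_{m'}\le c(\varrho)\Big(1+\int_{B_\varrho}\hat s^m\Big)^{n/(n-1)},\qquad 0<\varrho\le1. \tag{4.9}$$

The next two subsections pass from $W_m$ back to $\hat s^m$. The latter can be arbitrarily larger when $\Phi'$ is steep.

### 4.3. A weighted estimate for the stress

In Sections 4.3–4.5 we take $t_*=1-\varepsilon$. Let $\beta=100n^2$. Define $\chi(y)=(ye^{1-y})^\beta$ on $[0,1]$, with $\chi=0$ for $y\le0$ and $\chi=1$ for $y\ge1$. For $y>0$ put $b=\chi'/\chi=\beta(1-y)_+/y$. Then

$$yb\le\beta,\quad|b'|\le\frac{2b^2}\beta+2\beta,\quad y|b'|\le b+\beta,\quad(1+b)^n\chi+|\chi''|\le c. \tag{4.10}$$

Given $\gamma,r_0>0$, we call $(r,\bar u)$ *admissible* if $r:\mathbb R^n\to[r_0,\frac18]$ is $1$-Lipschitz, $\bar u$ is Lipschitz on $B_{3/4}$, and

$$|D\bar u|\le1-2\varepsilon,\qquad|u-\bar u|\le\gamma r\quad\text{in }B_{3/4}.$$

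**Lemma 4.2.** *There are $\gamma\in(0,\varepsilon]$ and $c_*\ge1$ with the following property. Let $(r,\bar u)$ be admissible. Let $G$ be smooth and convex, with $|DG|\le\sqrt n$ and $\{G<0\}\subset B_{5/8}$. Put $w=ts\,\hat s^{m-1}$ and evaluate $\chi$ at $y=-G/r$. Then*

$$\int w\chi\le c_*\Big(1+\int_{B_1}W+\int w\,r\chi'\,\Delta G\Big). \tag{4.11}$$

*Proof.* Write $\langle\,\cdot\,\rangle=\int w\chi\,(\cdot)\,dx$ and

$$\mathcal S:=1+\langle1\rangle+\int_{B_1}W+\int w\,r\chi'\Delta G .$$

We have $\hat s^m\le2w+2^m$. So (4.6) with $a=(1+b)|f|$ and (4.10) give

$$\int\chi\big[\hat s^m+\hat s^{m-1}(1+b)|f|+\hat s^{m-2}|f|^2\big]\le c\,\mathcal S .$$

This controls every term containing $f$ below. We also use

$$Dy=-\frac{DG+yDr}r,\qquad|D(r\chi'DG)|\le c+c\,r\chi'\Delta G. \tag{4.12}$$

Set $\psi=\hat s^{m-1}\chi$ and

$$\mathsf a=rh\,\mathbf 1_H,\qquad\mathsf e=bP\,DG,\qquad V=(m-1)\mathsf a-\mathsf e .$$

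Then

$$rP\,D\psi=\psi\,(V-by\,PDr). \tag{4.13}$$

*Step 1: the Bochner identity.* Take $\Xi=r^2\chi$ in (4.7), so that $D\Xi=r\chi\big(-bDG+(2-by)Dr\big)$. Let $\mathcal D=\int g\,ts\,\chi r^2|DP|^2$. The second integral in (4.7) contributes $(m-1)\langle|\mathsf a|^2\rangle$. We split the third integral into four parts.

* The part with $X\cdot DG$ over $H$ equals $-\langle\mathsf a\cdot\mathsf e\rangle$.
* The part with $X\cdot DG$ over $\{1<s\le2\}$ is at most $c\sqrt{\mathcal D}+c\,\mathcal S$ in modulus, by (4.2) and $b^2\chi\le c$.
* The part with $Dr$ is at most $c\sqrt{\mathcal D\mathcal S}+c\,\mathcal S$ in modulus, by (4.2).
* In the remaining part we use $g\,tsY=(I-Q)DW$ and integrate by parts. By (4.12) and $W\le g\,ts\le w$,

$$\Big|\int r\chi'(I-Q)DW\cdot DG\Big|\le c\int W\big(1+r\chi'\Delta G+b\chi\,r|DP|\big)\le c\,\mathcal S+c\sqrt{\mathcal D\mathcal S}.$$

Thus $\frac18\mathcal D+\langle\mathsf a\cdot V\rangle\le c\,\mathcal S$. By (4.2), $\langle|\mathsf a|^2\rangle\le2n\mathcal D+c\,\mathcal S$. Hence

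$$\frac1{16n}\langle|\mathsf a|^2\rangle+\langle\mathsf a\cdot V\rangle\le c\,\mathcal S. \tag{4.14}$$

*Step 2: the inner variation.* Take $\xi=\psi rb\,DG=\hat s^{m-1}r\chi'DG$ in (4.4). Let $W^*$ be the primitive in $t$ of $s\hat s^{m-1}$ vanishing at $0$. Then $W^*\le\min\{w,W+2^m\}$ and

$$\int\Phi(t)\operatorname{div}\xi=-\int r\chi'DW^*\cdot DG=\int W^*\operatorname{div}(r\chi'DG).$$

By (4.12), the right side of (4.4) is at most $c\,\mathcal S$ in modulus. By (4.13), its left side equals

$$\big\langle\mathsf e\cdot V+(1-by)\,\mathsf e\cdot PDr-b'PDG\cdot(PDG+yPDr)+rb\,Q:D^2G\big\rangle .$$

Using (4.10) and Young's inequality we obtain

$$-\langle\mathsf e\cdot V\rangle\le\frac3\beta\langle|\mathsf e|^2\rangle+c\,\mathcal S .$$

Add $(m-1)$ times (4.14), and use $|\mathsf e|^2\le2|V|^2+2(m-1)^2|\mathsf a|^2$:

$$\langle|V|^2\rangle+\frac{m-1}{16n}\langle|\mathsf a|^2\rangle\le\frac6\beta\langle|V|^2\rangle+\frac{6(m-1)^2}\beta\langle|\mathsf a|^2\rangle+c\,\mathcal S .$$

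The choice of $\beta$ lets us absorb both terms. Therefore

$$\langle|V|^2\rangle\le c\,\mathcal S. \tag{4.15}$$

*Step 3: the outer variation.* Take $\varphi=\psi(u-\bar u)$ in (4.3). By (4.13) and admissibility,

$$\int s\psi\,(t-P:D\bar u)\le\gamma\int s\psi\,(|V|+\beta)+\gamma\int\psi|f| .$$

On $H$ we have $t-P:D\bar u\ge\varepsilon$ and $w\chi\le s\psi\le2w\chi$. Outside $H$, both $s\psi$ and $s\psi|V|=s\psi|\mathsf e|$ are bounded by $c$. With (4.15) this yields $\langle1\rangle\le c+c\gamma\,\mathcal S$, where $c$ does not depend on $\gamma$. Choosing $\gamma$ small proves (4.11). ∎

### 4.4. Choosing the cut-off

The last term in (4.11) is harmful where $r$ is large. We remove it by making $G$ flat there.

**Proposition 4.3.** *There is $\delta_0>0$ with the following property. Let $(r,\bar u)$ be admissible, let $Z=\{r>r_0\}$, and let $L\ge1$ satisfy $\int_{B_1}\hat s^m\le e^L$. If*

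$$r_0^2L+r_0^{2-n}|Z|\le\delta_0, \tag{4.16}$$

*then*

$$\int_{B_{1/(4\sqrt n)}}\hat s^m\le c\Big(1+\int_{B_1}W\Big).$$

*Proof. Step 1: an auxiliary minimum problem.* Let $\ell=r_0/(2\sqrt n)$, and let $\varphi$ be a smooth probability density supported in $(-\ell,\ell)$. To probability measures $\mu_1,\dots,\mu_n$ on $\mathbb R$ with finite second moments we associate

$$G(x)=\sum_{j=1}^nG_j(x_j)-\frac12,\qquad G_j=|\cdot|*\varphi*\mu_j,\qquad\mathcal I=\int_{B_1}w\,\chi(-G/r).$$

The function $G$ is smooth and convex, $|DG|\le\sqrt n$, and $G_j''=2\varphi*\mu_j$. Put $\lambda_0=16nc_*r_0^2$, and let $\lambda_1=\lambda_1(n)$ be fixed in Step 3. We minimize

$$\mathcal J=\sum_j\int z^2\,d\mu_j(z)+\lambda_0\log(1+\mathcal I)-\lambda_1\int_Zr^{2-n}\arctan(G/r)\,dx .$$

The last two terms are bounded, so minimizing sequences have bounded second moments. Along a subsequence the measures converge narrowly and the functions $G$ converge pointwise. By lower semicontinuity of the moments and dominated convergence, a minimizer exists.

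Comparison with Dirac masses at the origin gives

$$\sum_j\int z^2d\mu_j\le c\,(r_0^2L+r_0^{2-n}|Z|)\le c\,\delta_0 .$$

For small $\delta_0$ it follows that $\big|G(x)-\sum_j|x_j|+\frac12\big|\le\frac18$. Hence $\{G<0\}\subset B_{5/8}$, and $\chi(-G/r)=1$ on $B_{1/(4\sqrt n)}$.

*Step 2: first variation.* Fix $j$ and an interval $J\subset\mathbb R$. Replace the restriction $\mu_j|_J$ by the average of its translates by $\pm\tau$. The second moment increases by $\tau^2\mu_j(J)$. The function $G$ increases by $\tau^2\omega_J(x_j)+o(\tau^2)$, uniformly in $x$, where $\omega_J=\varphi*(\mu_j|_J)\ge0$. Minimality gives

$$\frac{\lambda_0}{1+\mathcal I}\int\frac{w\chi'}r\,\omega_J(x_j)\,dx+\lambda_1\int_Z\frac{r^{1-n}\,\omega_J(x_j)}{1+(G/r)^2}\,dx\le\mu_j(J). \tag{4.17}$$

Both terms on the left are nonnegative. Taking $J=\mathbb R$ and summing over $j$, we get

$$\int\frac{w\chi'}r\,\Delta G\le\frac{2n(1+\mathcal I)}{\lambda_0}. \tag{4.18}$$

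*Step 3: flatness.* Suppose $\chi'(y(x^0))>0$ and $r(x^0)>2r_0$. Then $|G(x^0)|\le r(x^0)$. Consider the cube centred at $x^0$ with half-side $r(x^0)/(2\sqrt n)$, a number larger than $2\ell$. On this cube,

$$\tfrac12r(x^0)\le r\le\tfrac32r(x^0),\qquad|G|/r\le2+\sqrt n .$$

In particular the cube lies in $Z$.

Take $J=(x^0_j-\ell,x^0_j+\ell)$. The function $\omega_J$ has integral $\mu_j(J)$ and is supported within distance $2\ell$ of $x_j^0$. Integrating over the cube, the second integral in (4.17) is at least $c_1(n)\mu_j(J)$, with $c_1(n)>0$.

Choose $\lambda_1=2/c_1(n)$. Then (4.17) forces $\mu_j(J)=0$, so $G_j''(x^0_j)=0$. This holds for every $j$, hence $\Delta G(x^0)=0$.

*Step 4: conclusion.* By Step 3, $r\le2r_0$ wherever $\chi'\Delta G\neq0$. By (4.18),

$$\int w\,r\chi'\Delta G\le4r_0^2\int\frac{w\chi'}r\Delta G\le\frac{1+\mathcal I}{2c_*}.$$

Inserting this in (4.11) gives $\mathcal I\le c(1+\int_{B_1}W)$. Since $\hat s^m\le2w+2^m$, the proof is complete. ∎

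Admissible pairs exist when the gradient is large only on a small set.

**Lemma 4.4.** *Let $S=\{x\in B_1:t>1-4\varepsilon\}$ and $0<r_0\le\frac18$. If $|S|$ is smaller than a constant depending on $n,p,\varepsilon$, there is an admissible pair with $|\{r>r_0\}|\le c|S|$.*

*Proof.* Let $Z_0$ be the open set where the Hardy–Littlewood maximal function of $\mathbf 1_S$ exceeds $2^{-n}\varepsilon$. Then $|Z_0|\le c|S|$, and $d(z):=\operatorname{dist}(z,\mathbb R^n\setminus Z_0)\le c|S|^{1/n}$. Define

$$r(x)=\max\Big\{r_0,\ \sup_z\big(d(z)/\gamma-|x-z|\big)\Big\},\qquad\bar u(x)=\operatorname{av}_{B_{\gamma r(x)}(x)}u .$$

The function $r$ is $1$-Lipschitz, and $r\le\frac18$ for small $|S|$. The set $\{r>r_0\}$ is covered by the balls $B_{d(z)/\gamma}(z)$, and $B_{d(z)}(z)\subset Z_0$. By Vitali's lemma its measure is at most $(5/\gamma)^n|Z_0|$.

Since $\gamma r(x)\ge d(x)$, some point outside $Z_0$ lies within distance $\gamma r(x)$ of $x$. Hence $S$ occupies at most a fraction $\varepsilon$ of $B_{\gamma r(x)}(x)$. It follows that

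$$|D\bar u(x)|\le(1+\gamma)\operatorname{av}_{B_{\gamma r(x)}(x)}t\le(1+\varepsilon)(1-3\varepsilon)\le1-2\varepsilon .$$

Finally, $|u-\bar u|\le\gamma r$ because $|Du|\le1$. ∎

### 4.5. Lowering the gradient bound

**Proposition 4.5.** *There is $\delta=\delta(n,p,\varepsilon)>0$ with the following property. Assume (4.1) with $t_*=1-\varepsilon$. Let $L\ge1$ satisfy $\int_{B_1}\hat s^n\le e^L$, and put*

$$\mathcal E:=\frac1{\Phi(1-4\varepsilon)}\int_{B_1}\Phi(t)\,dx .$$

*If*

$$\mathcal E+[f]_{B_1}+\min\big\{\mathcal EL^{(n-2)/2},\ \|u\|^2_{L^\infty(B_1)}L\big\}\le\delta, \tag{4.19}$$

*then $|Du(0)|\le1-\varepsilon/2$.*

*Proof. Step 1: integrability of the stress.* Choose $r_0^2$ to be a small multiple of $1/L$, and note that $|S|\le\mathcal E$. If the first entry of the minimum in (4.19) is at most $\delta$, use the pair from Lemma 4.4. Otherwise use $r\equiv r_0$ and $\bar u=0$. In both cases the pair is admissible and satisfies (4.16), provided $\delta$ is small.

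The same applies to $u(\varrho\,\cdot)/\varrho$, with $\delta$ depending on $\varrho$. Proposition 4.3 thus gives

$$\int_{B_{\varrho/(4\sqrt n)}}\hat s^m\le c(\varrho)\Big(1+\int_{B_\varrho}W_m\Big).$$

We have $\int_{B_1}W_1\le\int_{B_1}\Phi(t)\le\mathcal E\le1$. Alternate the last display with (4.9), along the exponents $m=(n/(n-1))^i$, and stop at the first $m>n/2$. This exponent is at most $n$. We obtain a radius $\varrho=\varrho(n)$ such that

$$\int_{B_\varrho}\hat s^m\le c,\qquad n/2<m\le n. \tag{4.20}$$

*Step 2: De Giorgi iteration.* For $k\ge1-\varepsilon$ let $v=(t-k)_+$, and take $\Psi=v\eta^2$ in (4.5). We have $ts(X+Y)\cdot Dt\ge(p-1)s|Dt|^2$ on $\{t>k\}$. Using (4.2), $v\le1$ and Young's inequality,

$$\int\eta^2|Dv|^2\le c\int_{\{t>k\}}\big(s|D\eta|^2+\eta^2|f|^2\big). \tag{4.21}$$

Set $\alpha_1=\frac1n-\frac1{2m}>0$, $a_i=\delta\,4^{-i/\alpha_1}$ and $k_0=1-\varepsilon$. With $F$ as in (2.1), define

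$$k_{i+1}=k_i+C\big(2^ia_i^{\alpha_1}+a_i^{1/n}F(a_i)\big),\qquad E_i=\{t>k_i\}\cap B_{\varrho(1+2^{-i})/2}.$$

We claim that $|E_i|\le a_i$ if $C$ is large. For $i=0$ this follows from $|E_0|\le\mathcal E$. Assume it for $i$, and apply (4.21) with $k=k_i$ and a standard cut-off. The $W^{1,1}$ Sobolev inequality, Hölder's inequality and (4.20) give

$$(k_{i+1}-k_i)|E_{i+1}|^{1-1/n}\le c\int|D(\eta v)|\le c\,a_i^{1-1/n}\big(2^ia_i^{\alpha_1}+a_i^{1/n}F(a_i)\big).$$

This proves the claim for $i+1$.

Since $F$ is nonincreasing, $\lim k_i\le k_0+c(\delta^{\alpha_1}+[f]_{B_1})\le1-\varepsilon/2$ for small $\delta$. Hence $t\le1-\varepsilon/2$ in $B_{\varrho/2}$. ∎

### 4.6. A stress bound in case (b)

Under (b), the ratio $\Phi'(M)/\Phi'(M/2)$ can be arbitrarily large, so it does not provide a useful $L$. The next estimate does.

**Proposition 4.6.** *Let $n>2$ and $0<\sigma<2/(n-2)$. Assume (4.1) and, for some $K\ge1$,*

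$$\int_{B_1}\Phi(t)\le1,\qquad\|u\|_{L^\infty(B_1)}\le\frac1{12},\qquad\mathcal R\le K(1+\Phi)^\sigma\ \text{ on }[\tfrac12,1].$$

*Then $\int_{B_{1/4}}\hat s^n\le cK^c$.*

*Proof.* We may assume $H\ne\emptyset$. Put $\phi=1+\Phi(t)$ and $\alpha=1-\sigma(n-2)/2>0$. On $\{s\ge4\}$ we have

$$s\le3K\phi^{1+\sigma},\qquad c\nu\ge(K\phi^\sigma)^{-1/2}s^m,\qquad c\nu\ge K^{-1/2}\phi^m. \tag{4.22}$$

The first bound follows by integrating $\Phi''\le2K(1+\Phi)^\sigma\Phi'$ from $t_*$. The second follows from $\Phi'\sqrt{\mathcal R}=\tau\Phi''/\sqrt{\mathcal R}$. For the third, Jensen's inequality gives $W\ge\Phi(t)^m-2^m$, which suffices when $\Phi(t)\ge4$. When $\Phi(t)<4$, use the second bound.

*Step 1: a cut-off depending on $u$.* Let $G=|x|^2-8|u|^2$. For $a\in[\frac14,\frac12]$ set

$$\mathcal O_a=\{x\in B_1:G<a\},\qquad I(a)=1+\int_{\mathcal O_a}\hat s .$$

Then $B_{1/2}\subset\mathcal O_a\subset B_{3/4}$ and $|DG|\le4$. Let $\eta=(a-G)_+$. Let $t_2$ satisfy $\Phi'(t_2)=2$, and put $\hat t=\max\{t,t_2\}$.

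Use (4.3) with $\varphi=16\hat t^2\eta u$, and subtract (4.4) with $\xi=2\eta x$. The right sides of both identities are bounded by $c$. Thus

$$\int(16\hat t^2-2)\,ts\,\eta+\int s\,D\eta\cdot\big(16\hat t^2P^Tu-2tQx\big)\le c-16\int\eta\,u\cdot PD\hat W, \tag{4.23}$$

where $\hat W=\int_{t_2}^{\hat t}2\tau\Phi'(\tau)\,d\tau\le2\Phi(t)\mathbf 1_H$. After an integration by parts, the last term is at most $c+c\int_{\mathcal O_a\cap H}\Phi(t)|DP|$.

Outside $H$, the second integrand in (4.23) is bounded. On $H\cap\mathcal O_a$ we have $D\eta=-DG$ and

$$16t^2P^Tu-2tQx=-tQ\,DG+16t^2(I-Q)P^Tu .$$

The first term on the right contributes $ts\,QDG\cdot DG\ge0$. For the second, the singular value decomposition of $P$ gives

$$|(I-Q)P^Tu|\le|u|\max_i(1-q_i)\sqrt{q_i}\le n\,q_2^{1/n}.$$

Also $16\hat t^2-2\ge2$. Therefore, whenever $\frac14\le a-d<a+d\le\frac12$,

$$d\,I(a-d)\le c+c\int_{\mathcal O_a\cap H}\big(s\,q_2^{1/n}+\Phi(t)|DP|\big). \tag{4.24}$$

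*Step 2: the part of rank at least two is small.* Apply Lemma 4.1 with $m=1$ and the cut-off $\min\{1,(a+d-G)_+/d\}$. Since $\Phi(t)\le s$ and $\int\Phi(t)\le1$,

$$\int_{\mathcal O_a\cap H}\Phi(t)|DP|\le\Big(\int_{\mathcal O_a\cap H}s|DP|^2\Big)^{1/2}\le\frac cd\,I(a+d)^{1/2}.$$

On $\{s\ge4\}$, (4.8) and (4.22) give

$$s\,q_2^{1/n}\le c(\det T)^{1/n}\big(K^{(n-2)/2}\phi^{1-\alpha}\big)^{1/n}.$$

Let $A\ge1$. Where $s<4$ or $\phi\le A$ we have $s\le cKA^{1+\sigma}$. On the remaining set we use Hölder's inequality, Lemma 4.1 and $\int_{\{\phi>A\}}\phi^{1-\alpha}\le cA^{-\alpha}$. This gives

$$\int_{\mathcal O_a\cap H}s\,q_2^{1/n}\le cKA^{1+\sigma}+\frac cd\,K^{1/2}A^{-\alpha/n}I(a+d).$$

Choose $A=(CK/d^2)^{n/\alpha}$ with $C$ large. Then (4.24) and Young's inequality yield

$$I(a-d)\le\tfrac12I(a+d)+c(K/d)^c .$$

By Lemma 2.2, $\int_{B_{1/2}}\hat s\le cK^c$.

*Step 3: higher powers.* In the first inequality of (4.8), estimate one factor $\nu$ by the third bound in (4.22) and the other $n-2$ factors by the second. On $\{s\ge4\}$ this gives

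$$(\det T)^{1/(n-1)}\ge c^{-1}K^{-1/2}s^m\phi^{\alpha/(n-1)}\ge c^{-1}K^{-3/2}s^{m+\alpha'},\qquad\alpha'=\frac\alpha{(n-1)(1+\sigma)} .$$

So each application of Lemma 4.1 raises the integrability exponent of $\hat s$ from $m$ to $m+\alpha'$, at the cost of a power of $K$. Finitely many applications, on balls between $B_{1/2}$ and $B_{1/4}$, reach the exponent $n$. ∎

## 5. Proof of Theorem 2

### 5.1. Smooth solutions

Let $v$ be smooth on the closure of a ball $B_R$ and solve (2.2) with the integrand $\Phi_j$ of Lemma 3.1. Put

$$\mathcal M=2+\operatorname{av}_{B_R}\Phi_j(|Dv|)+[f]_{B_R},$$

and add $\|v\|_{L^\infty(B_R)}/R$ in case (d).

**Claim.** *There are $\alpha\in(0,1)$ and $C\ge1$, independent of $j$, with the following property. Let $M\ge C\mathcal M^{1/\alpha}$ and $d=RM^{-\alpha}$. If $B_d(x_1)\subset B_R$ and $|Dv|\le M$ in $B_d(x_1)$, then $|Dv(x_1)|\le(1-\varepsilon/2)M$.*

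To prove this, rescale by

$$u(x)=\frac{v(x_1+dx)}{dM},\qquad\tilde\Phi(t)=\frac{\Phi_j(Mt)}{M\Phi_j'(t_*M)},\qquad\tilde f(x)=\frac{d\,f(x_1+dx)}{\Phi_j'(t_*M)} .$$

Write $\Theta=\Phi_j((1-4\varepsilon)M)\ge M^p/c$. Since $\mathcal M\le M^\alpha$,

$$\mathcal E\le c\,M^{(n+1)\alpha}\,\Theta^{-1},\qquad[\tilde f]_{B_1}\le c\,M^{\alpha-(p-1)} .$$

In particular, (4.1) holds when $\alpha$ is small and $C$ is large.

In cases (a), (c) and (d), take $t_*=1-\varepsilon$ and $L=cL_j(M)$. The minimum in (4.19) is bounded as follows:

* in case (a), by $\mathcal E$;
* in case (c), by $cM^{(n+1)\alpha}\Theta^{\sigma(n-2)/2-1}$;
* in case (d), by $cM^{4\alpha-2+q}$.

For small $\alpha$, each is at most a negative power of $M$, up to a constant. Proposition 4.5 then proves the Claim.

In case (b), first take $t_*=1-4\varepsilon$. Then $\int_{B_1}\tilde\Phi(t)\le\mathcal E\le1$. By Lemma 3.1, the ratio bound in Proposition 4.6 holds with $K\le c\Theta^c$. Moreover,

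$$\int_{B_1}t^{n+1}\le\int_{B_1}t^p\le cM^{(n+1)\alpha-p}.$$

By Morrey's inequality, $\|u\|_{L^\infty}\le1/12$ after subtracting a constant. Proposition 4.6 gives $\int_{B_{1/4}}\hat s^n\le c\Theta^c$.

Changing to $t_*=1-\varepsilon$ only decreases $s$. So we may apply Proposition 4.5 on $B_{d/4}(x_1)$ with $L=c\log\Theta$. The quantity $\mathcal E(\log\Theta)^{(n-2)/2}$ is again at most a negative power of $M$, up to a constant. This proves the Claim.

Now set

$$M_i=C\mathcal M^{1/\alpha}(1-\varepsilon/2)^{-i},\qquad R_i=R\Big(\frac12+\sum_{l=1}^iM_l^{-\alpha}\Big).$$

Enlarging $C$, we have $R_i\le R$ for all $i$. The bound $|Dv|\le M_i$ in $B_{R_i}$ holds for large $i$. By the Claim it passes from $i$ to $i-1$. Hence

$$\|Dv\|_{L^\infty(B_{R/2})}\le C\mathcal M^{1/\alpha}. \tag{5.1}$$

### 5.2. Passage to the limit

Let $2B\Subset\Omega$. Let $u_\tau$ and $f_\tau$ be mollifications of $u$ and $f\mathbf 1_B$. By Jensen's inequality, we can choose $j=j(\tau)\to\infty$ so that

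$$\limsup_{\tau\to0}\int_B\Phi_j(|Du_\tau|)\le\int_B\Phi(|Du|).$$

Let $v_\tau$ minimize $\int_B[\Phi_j(|Dw|)-f_\tau\cdot w]$ in $u_\tau+W^{1,2}_0(B)$. Minimality, the embedding $W_0^{1,1}\subset L^{n/(n-1)}$ and Young's inequality give

$$\limsup_{\tau\to0}\ \operatorname{av}_B\Phi_j(|Dv_\tau|)\le c\big(1+\operatorname{av}_B\Phi(|Du|)+[f]_B^{p/(p-1)}\big).$$

In case (d), comparison with the nearest point projection onto a ball of $\mathbb R^N$ shows that $\|v_\tau\|_{L^\infty}\le\|u\|_{L^\infty(2B)}$.

By (5.1), the gradients $Dv_\tau$ are uniformly bounded on compact subsets of $B$. Along a subsequence, $v_\tau\to v\in u+W^{1,p}_0(B)$ weakly in $W^{1,p}$ and strongly in $L^{n/(n-1)}$. The limit $v$ satisfies the bound (1.5).

On every $B'\Subset B$, the local gradient bound, the convergence $\Phi_j\to\Phi$ and lower semicontinuity give

$$\int_{B'}\Phi(|Dv|)\le\liminf_{\tau\to0}\int_B\Phi_j(|Dv_\tau|).$$

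Letting $B'$ increase to $B$ and using the minimality of $v_\tau$, we find $\mathcal F(v;B)\le\mathcal F(u;B)$.

Thus $u$ and $v$ both minimize, and $z\mapsto\Phi(|z|)$ is affine on the segment $[Du(x),Dv(x)]$ for almost every $x$. By (1.3), this function is strictly convex near every $z$ with $|z|>1$. Hence $Du=Dv$ almost everywhere on $\{|Du|>1\}$, and (1.5) follows. ∎

## 6. Proofs of Theorems 1 and 3

### 6.1. Boundary data that force singularities

Let $\mathbb D\subset\mathbb C$ be the unit disc and $\Omega=\mathbb D\times(-1,1)^{n-2}$, with points $(\zeta,y)$. We regard $\mathbb C$ as a subspace of $\mathbb R^N$.

Fix a compact set $\mathcal K\subset(-1,1)^{n-2}$ of positive measure and empty interior. Choose distinct points $y_j\in(-1,1)^{n-2}\setminus\mathcal K$ whose set of accumulation points is $\mathcal K$. Choose $\varrho_j\le1$ so that the balls $B_{\varrho_j}(y_j)$ are pairwise disjoint and lie in the cube. Set

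$$\Sigma=\{\tfrac12<|\zeta|<1\}\times\mathcal K .$$

**Proposition 6.1.** *Let $\Phi(t)\ge t^p/p$ be strictly convex, with $\Phi(0)=0$ and $p>1$. Let $M_j\to\infty$, let $\tau_j\in(0,1]$, and let $k_j\ge5/\varrho_j$ be integers. Assume*

$$\sum_jk_j^{2-n}\int_0^5\Phi\Big(M_j\Big[1-\frac{(\xi-\tau_j)_+^2}{50}\Big]\Big)\xi^{n-3}\,d\xi<\infty, \tag{6.1}$$

$$2^{k_j^2}\omega_j\to0,\qquad\text{where}\quad\omega_j:=\sup_{t\ge0}\frac{(t-M_j)_+}{1+(\tau_j/k_j)^{n-2}\Phi(t)} . \tag{6.2}$$

*Then $\int_\Omega\Phi(|Dw|)$ has a minimizer $u$ with $\|u\|_{L^\infty}\le\sup_jM_j/k_j$ such that, for every open set $\mathcal U\subset\Omega$ meeting $\Sigma$,*

$$\|Du\|_{L^\infty(\mathcal U)}=\infty,\qquad\operatorname{ess\,osc}_{\mathcal U}u\ge\liminf_j\frac{M_j}{2k_j}.$$

*Proof. Step 1: the boundary datum.* Define the winding maps

$$v_k(\zeta)=(1+k^2)^{-1/2}\,|\zeta|\,(\zeta/|\zeta|)^k .$$

In polar coordinates one checks that

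$$|Dv_k|=1,\quad|v_k|\le\frac1k,\quad|\Delta v_k|\le\frac k{|\zeta|},\quad\operatorname{div}\big(|\zeta|^{k^2-1}Dv_k\big)=0. \tag{6.3}$$

Let $\vartheta_j(\xi)=\big(1-(\xi-\tau_j)_+^2/16\big)_+$ and

$$u_0(\zeta,y)=\sum_jM_j\,v_{k_j}(\zeta)\,\vartheta_j(k_j|y-y_j|).$$

The summands have disjoint supports. On the $j$-th support, with $\xi=k_j|y-y_j|\le5$,

$$|Du_0|\le M_j\big(\vartheta_j^2+(\vartheta_j')^2\big)^{1/2}\le M_j\Big[1-\frac{(\xi-\tau_j)_+^2}{50}\Big].$$

By (6.1) and Poincaré's inequality in $y$, the series converges in $W^{1,p}(\Omega)$ and has finite energy. Let $u$ be the unique minimizer in $u_0+W_0^{1,p}(\Omega)$. Projection onto a ball of $\mathbb R^N$ gives the stated bound for $\|u\|_{L^\infty}$.

*Step 2: rigidity on discs.* Let $C_j=B_{\tau_j/k_j}(y_j)$. For almost every $y\in C_j$ we have $u(\cdot,y)\in M_jv_{k_j}+W_0^{1,1}(\mathbb D)$. Put $e_j=Dv_{k_j}:D_\zeta u-M_j$. By (6.3),

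$$\int_{\mathbb D}|\zeta|^{k_j^2-1}e_j\,d\zeta=0 .$$

So the positive and negative parts of $e_j$ have the same weighted integral. Since $e_j\le|Du|-M_j$,

$$\int_{\{1/2<|\zeta|<1\}}|e_j|\,d\zeta\le2^{k_j^2}\int_{\mathbb D}(|Du|-M_j)_+\,d\zeta .$$

Averaging over $C_j$ and using (6.2), we obtain

$$\operatorname{av}_{C_j}\int_{\{1/2<|\zeta|<1\}}|e_j|\,d\zeta\le c\,2^{k_j^2}\omega_j\Big(1+\int_\Omega\Phi(|Du|)\Big)\longrightarrow0. \tag{6.4}$$

*Step 3: conclusion.* Let $\mathcal U$ meet $\Sigma$. There is a smooth probability density $\psi(\zeta)$, supported in the open annulus, such that $\operatorname{supp}\psi\times C_j\subset\mathcal U$ for infinitely many $j$. By (6.4),

$$\operatorname{av}_{C_j}\int\psi\,Dv_{k_j}:D_\zeta u\,d\zeta=M_j+o(1).$$

For these $j$, the left side is at most $\|Du\|_{L^\infty(\mathcal U)}$. After integrating by parts and using (6.3), it is also at most $(2k_j+\|D\psi\|_{L^1})\operatorname{ess\,osc}_{\mathcal U}u$. Both assertions follow. ∎

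### 6.2. Proof of Theorem 1

For $j\ge2$ take $M_j=j$ and $\tau_j=1$. Given $P_1,\dots,P_{j-1}$, choose $k_j\ge\max\{j,5/\varrho_j\}$ with

$$k_j^{2-n}\Big(2+\sum_{i<j}j^{2P_i}\Big)\le2^{-j}.$$

Then choose an integer $P_j>P_{j-1}$ with $P_j\ge j^24^{k_j^2}$.

Since $\sum_{i>j}(j/i)^{2P_i}\le\sum_{i>j}e^{-2i}\le1$, we have $k_j^{2-n}\Phi(j)\le2^{-j}$. This gives (6.1). Bernoulli's inequality gives $\Phi(t)\ge2P_j(t-j)/j$. Hence $\omega_j\le k_j^{n-2}4^{-k_j^2}$, which gives (6.2).

Proposition 6.1 applies and produces a bounded minimizer. Its gradient lies in every $L^\ell$ with $\ell<\infty$, so it is Hölder continuous. ∎

### 6.3. Proof of Theorem 3

Choose $\lambda$ with

$$\max\Big\{\frac1\sigma,\frac{n-4}2\Big\}<\lambda<\frac{n-2}2 .$$

We define $\Phi(0)=0$ and

$$\Phi'(t)=t^{p-1}a(t),\qquad\log a(t)=(\lambda+1)\sum_j\int_0^t\frac{\phi_j(z)}{T_j-z}\,dz .$$

Here $\phi_j$ is smooth, $0\le\phi_j\le1$, it is supported in $\big(T_j/4,\,T_j(1-\tau_j^2/2)\big)$, and it equals one on $[T_j/2,\,T_j(1-\tau_j^2)]$. We require $T_1\ge4$ and $T_{j+1}\ge4T_j$.

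The number $a_j:=a(T_j/4)\ge1$ depends only on the first $j-1$ steps. Since $q(n-2)/2>p$, we can choose $T_j$ so large that $k_j:=\lceil T_j^{q/2}\rceil$ satisfies

$$k_j\ge5/\varrho_j,\qquad a_jT_j^pk_j^{2-n}\le2^{-j}. \tag{6.5}$$

Put $\tau_j=e^{-Ck_j^2}$ and $M_j=T_j(1-2\tau_j^2)$, where $C\ge1$ is fixed below.

For $T_j/4\le t\le T_j(1-\tau_j^2/2)$, write $\omega=1-t/T_j$. Integration gives, with constants depending only on $p$ and $\lambda$,

$$a(t)\approx a_j\omega^{-\lambda-1},\qquad c^{-1}\omega^{-\lambda}\le\Phi(t)\le c\,a_jT_j^p\,\omega^{-\lambda}. \tag{6.6}$$

*Ellipticity and growth.* On this interval,

$$p-1\le\mathcal R\le p-1+(\lambda+1)/\omega\le c(1+\Phi)^{1/\lambda}\le c(1+\Phi)^\sigma .$$

Outside these intervals, $\mathcal R=p-1$. Clearly $\Phi(t)\ge t^p/p$.

For $T_j/4\le t\le T_{j+1}/4$, (6.5) and (6.6) give $a(t)\le c\,k_j^{n-2}\tau_j^{-2\lambda-2}$. Hence $\log\Phi(t)\le p\log t+ck_j^2\le ct^q$.

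*Condition (6.1).* At $t=M_j[1-(\xi-\tau_j)_+^2/50]$, with $0<\xi\le5$, we have $t\ge T_j/4$ and

$$\omega\ge2\tau_j^2+(\xi-\tau_j)_+^2/100\ge\xi^2/200 .$$

By (6.5) and (6.6), the $j$-th term in (6.1) is at most $c\,2^{-j}\int_0^5\xi^{n-3-2\lambda}d\xi$. The integral converges because $2\lambda<n-2$.

*Condition (6.2).* By (6.6), $\Phi'(T_j(1-\tau_j^2))\ge\tau_j^{-2\lambda-2}/c$. Convexity then gives

$$(t-M_j)_+\le T_j\tau_j^2+c\,\tau_j^{2\lambda+2}\Phi(t),\qquad\text{so}\qquad\omega_j\le T_j\tau_j^2+c\,k_j^{n-2}\tau_j^{2\lambda+4-n}.$$

Since $2\lambda+4-n>0$ and $T_j\le k_j^{2/q}$, condition (6.2) holds for $C$ large.

Proposition 6.1 now applies. Finally, $M_j/k_j\approx T_j^{1-q/2}$. This ratio is bounded for $q\ge2$, stays away from zero for $q=2$, and tends to infinity for $q<2$. The three remaining assertions follow. ∎
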